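# SDEs with large drifts in $L^\infty_tL^d_x$: uniqueness in law without smallness or divergence conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge3$. We prove that $dX=b(t,X)\,dt+\sqrt2\,dW$ has at most one law satisfying Krylov's estimate for every $b\in L^\infty_tL^d_x$, with no condition on the size or the divergence of $b$. This is the endpoint left open by Röckner and Zhao. Uniqueness holds in the larger class of solutions with $\int|b(t,X_t)|^m\,dt<\infty$ a.s., for some $m<2$. The main step is a Hölder estimate for $\partial_t-\Delta-b\cdot\nabla$ that depends only on $\|b\|_{L^\infty_tL^d_x}$. Three counterexamples complete the picture. Weak existence can fail in $L^\infty_tL^d_x$. Uniqueness among all weak solutions can fail even when $\operatorname{div}b=0$. Finally, $L^d$ can be replaced by the Lorentz space $L^{d,\nu}$ for every $\nu<\infty$, but not for $\nu=\infty$.

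## 1. Introduction

Let $d\ge3$ and let $b:[0,T]\times\mathbb R^d\to\mathbb R^d$ be Borel. We study
$$X_t=x+\int_0^tb(s,X_s)\,ds+\sqrt2\,W_t,\qquad 0\le t\le T.\tag{1}$$
A weak solution is required to satisfy $\int_0^T|b(t,X_t)|\,dt<\infty$ a.s.

The Lorentz spaces $L^{p,\nu}$ are equipped with genuine norms. We set $\|f\|_{\tilde L^{p,\nu}}=\sup_y\|f1_{B_1(y)}\|_{L^{p,\nu}}$ and define $\tilde L^p$ likewise. A solution satisfies *Krylov's estimate* if
$$\mathbb E\int_0^T|f(t,X_t)|\,dt\le C_{p,q}\sup_y\|f1_{B_1(y)}\|_{L^q_tL^p_x}\quad\text{for all }p,q\in(1,\infty)\text{ with }\frac dp+\frac2q<2.\tag{Kr}$$

### 1.1 Known results

Röckner and Zhao [1, Theorem 1.1] proved that (1) has exactly one law satisfying (Kr) in each of two cases:

* **(a)** $b=b_0+b_1$, where $b_0$ is small in $L^\infty_t\tilde L^{d,\infty}_x$ and $b_1\in L^q_tL^p_x$ with $d/p+2/q=1$, $d<p<\infty$.
* **(b)** $b\in L^\infty_t\tilde L^{d,\infty}_x$ and $\operatorname{div}b\in L^\infty_t\tilde L^p_x$ for some $p>d/2$.

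They left the general case $b\in L^\infty_tL^d_x$ open.

Case (a) has since been extended to drifts with small Morrey norm by Krylov [2] and Kinzebulatov [3]. Some of Krylov's uniqueness results are unconditional. Kinzebulatov and Vafadar [4] treat time-independent sums of a drift with form bound less than $4$ and a divergence-free $\mathrm{BMO}^{-1}$ drift. Luo and Zhao [5] prove strong well-posedness under small time-dependent form bounds. They also construct a divergence-free $b\in L^\infty_tL^d_x$ with a unique law but no strong solution. Each of these well-posedness results restricts either the size or the divergence of the critical part of the drift.

Weak solutions exist for $b\in L^q_tL^p_x$ with $d/p+1/q<1$ [6]. Uniqueness in law can fail when $p>d$ and $d/p+2/q>1$ [7]. It can also fail for divergence-free drifts when $d/p+1/q>1$ [8]. None of these ranges contains $(p,q)=(d,\infty)$.

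For the associated parabolic equation, the Hölder estimates known to me for $b\in L^\infty_tL^d_x$ require local smallness, a condition on $\operatorname{div}b$ [1, 9, 10], or the stronger norm $L^d_xL^\infty_t$ [11].

### 1.2 New results

**Hypothesis (H).** We have $b=a+c+e$ with $e\in L^2_tL^\infty_x$. There are $M<\infty$, $\nu\in[d,\infty)$ and $0\le\kappa<4(d-2)/d$ such that, for a.e. $t$ and all $\phi\in C_c^\infty(\mathbb R^d)$,
$$\|a(t)\|_{\tilde L^{d,\infty}}\le M,\qquad\int a(t)\cdot\nabla(\phi^2)\le\kappa\|\nabla\phi\|_2^2+M\|\phi\|_2^2,\tag{H1}$$
$$\|c(t)\|_{\tilde L^{d,\nu}}\le M.\tag{H2}$$

The constant $M$ is arbitrary. In particular, **every $b\in L^\infty_tL^d_x$ satisfies (H)**, with $b=c$.

Let $\mathcal S_m$ be the class of weak solutions of (1) with $\int_0^T|b(t,X_t)|^m\,dt<\infty$ a.s. Thus $\mathcal S_1$ consists of all weak solutions.

**Theorem 1.** *Assume (H). There is $m=m(d,M,\kappa,\nu)\in(1,2)$ such that the following hold for every $x\in\mathbb R^d$.*

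1. *Any two solutions in $\mathcal S_m$ have the same law. Every solution satisfying (Kr) belongs to $\mathcal S_m$.*
2. *If $c=0$, there is a solution satisfying (Kr).*
3. *If $b\in L^q_tL^p_x$ for some $p,q\in(1,\infty]$ with $d/p+m/q<1$, then a weak solution exists and all weak solutions have the same law.*

Cases (a) and (b) satisfy (H) with $c=0$ (see Section 2). So Theorem 1 contains the theorem of [1] and enlarges its uniqueness class. The new assertions are part 1 and the uniqueness in part 3. The existence assertions use known methods.

The extra condition in part 3 allows supercritical exponents, because $m<2$. For example, part 3 gives unconditional weak well-posedness for every $b\in L^\infty_tL^d_x\cap L^{2,\infty}_tL^\infty_x$, of any size.

The analytic core is the next theorem. For $z=(t,x)$ put
$$Q_r(z)=[t-r^2,t]\times\bar B_r(x),\qquad Q_r^-(z)=[t-r^2,t-r^2/2]\times B_{r/2}(x).$$

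**Theorem 2.** *Let $b=a+c$, where $a,c$ are smooth and bounded on $\mathbb R^{1+d}$ and satisfy (H1), (H2) for all $t$. There are $\delta,\alpha\in(0,1)$ and $C$, depending only on $d,M,\kappa,\nu$, with the following properties.*

1. *Let $r\le1$ and $k>0$. Let $v\ge0$ be smooth with $\partial_tv\ge\Delta v+b\cdot\nabla v$ on $Q_r(z)$. If $|\{v\ge k\}\cap Q_r^-(z)|\ge\frac14|Q_r^-(z)|$, then $v(z)\ge\delta k$.*
2. *Let $u$ be a smooth solution of $\partial_tu=\Delta u+b\cdot\nabla u+f$ on $\mathbb R^{1+d}$, with $u,\nabla u,f$ bounded. Put $r_*=d/(1-3\alpha/4)>d$. Then*
$$\|u\|_{C^{\alpha/2,\alpha}}+\sup_t\|\nabla u(t)\|_{\tilde L^{r_*}}\le C(\|u\|_\infty+\|f\|_\infty).$$

The last theorem shows that Theorem 1 cannot be extended in three natural directions.

**Theorem 3.** *Let $T=1$.*

1. *There is $b\in L^\infty_tL^d_x$ such that (1) has no weak solution, for any $x$.*
2. *There is a divergence-free $b\in L^\infty_tL^d_x$ such that (1) with $x=0$ has a strong solution whose law differs from that of the solution satisfying (Kr).*
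3. *There is $b\in L^\infty_tL^{d,\infty}_x\cap\bigcap_{q<2}L^q_tL^\infty_x$ such that (1) with $x=0$ has two solutions with different laws, both in $\bigcap_{m<2}\mathcal S_m$.*

So existence requires an additional hypothesis. One cannot take $m=1$ in Theorem 1(1), even in case (b) of [1]. One cannot take $\nu=\infty$ either. We do not determine the optimal $m$.

**Sources of ideas.** The logarithmic estimates follow Nash [12] and Moser [13]. The time-integrated Lorentz bound in Step 3 of Section 3 is of Meyer–Yamazaki type [14]. Selecting good layers by pigeonholing is familiar from the elliptic theory of Safonov and of Nazarov and Ural'tseva [9]. The route from Hölder continuity to gradient integrability and then to uniqueness is that of [1]. Theorem 3(2) is a pathwise version of convex integration with travelling bumps [15, 8]. The main new device is the self-improving inequality (10).

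## 2. Preliminaries

Let $g_\sigma$ be the kernel of $e^{\sigma\Delta}$. We use three standard consequences of the Hölder, Sobolev and Young inequalities:
$$\|h\phi\|_2\le C\|h\|_{L^{d,\infty}}\|\nabla\phi\|_2,\tag{2}$$
$$\|g_\sigma*V\|_p\le C\sigma^{-1+\frac d{2p}}\|V\|_{L^{d/2,\infty}}\qquad(d/2<p<\infty),\tag{3}$$
$$\big\||\nabla g_\sigma|*F\big\|_{\tilde L^P}\le C\sigma^{-\frac12-\frac d2(\frac1p-\frac1P)}\|F\|_{\tilde L^p}\qquad(1\le p\le P,\ \sigma\le1).\tag{4}$$
We also use $\tilde L^{d,\nu}\subset\tilde L^{d,\infty}\subset\tilde L^\ell$ for $1\le\ell<d$.

Conditions (H1) and (H2) are preserved, with the same constants, by extension by zero in time, time reversal, and convolution with a probability density. They are also preserved by the rescaling $b\mapsto rb(t_0+r^2t,x_0+rx)$ for $r\le1$.

**Cases (a) and (b) satisfy (H) with $c=0$.** In case (b), take $a=b$. A potential in $\tilde L^p$ with $p>d/2$ is form-bounded with arbitrarily small bound, so (H1) holds.

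In case (a), let $\varepsilon>0$ be small and put $G(t)=(\varepsilon^{-d}\|b_1(t)\|_p^p)^{1/(p-d)}$. Then $G\in L^2(0,T)$. Take $e=b_11_{\{|b_1|\le G\}}$, so that $\|(b_1-e)(t)\|_d\le\varepsilon$. Now $a=b-e$ is small in $L^\infty_t\tilde L^{d,\infty}_x$, and (H1) follows from (2) and a partition of unity.

For a bounded Borel field $h$, let $S(t,s)$ be the solution operator of $\partial_tu=\Delta u+h\cdot\nabla u$. It preserves positivity and contracts $L^\infty$.

**Lemma 4.** *Suppose $\int h(t)\cdot\nabla(\phi^2)\le\kappa'\|\nabla\phi\|_2^2+M\|\phi\|_2^2$ for all $t$ and $\phi\in C_c^\infty$. Let $p\in(1,\infty)$ satisfy $4(1-1/p)>\kappa'$. Then*
$$\|S(t,s)f\|_\infty\le C(t-s)^{-d/(2p)}\|f\|_p\qquad(0<t-s\le T),$$
*where $C=C(d,p,\kappa',M,T)$.*

*Proof.* By approximation, assume that $h$ is smooth and $0\le f\in C_c^\infty$. Put $u(t)=e^{-M(t-s)}S(t,s)f$. For every $P\ge p$,
$$\frac d{dt}\|u\|_P^P\le-\big(4(1-1/p)-\kappa'\big)\|\nabla u^{P/2}\|_2^2.$$
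In particular, these norms are nonincreasing. Use this inequality with exponent $2P$, and apply Nash's inequality $\|\phi\|_2^{2+4/d}\le C\|\nabla\phi\|_2^2\|\phi\|_1^{4/d}$ to $\phi=u^P$. This gives
$$\|u(t+\tau)\|_{2P}\le(C/\tau)^{d/(4P)}\|u(t)\|_P,$$
with $C$ independent of $P$. Iterate from time $s$ with $P=2^jp$ and $\tau=2^{-j-1}(t-s)$, $j\ge0$. ∎

## 3. Proof of Theorem 2(1)

Fix $b$. Let $\delta_*\in[0,1]$ be the largest constant for which the assertion holds for this $b$, over all $r\le1$, $z$, $k$ and $v$. We first show that $\delta_*>0$, using the boundedness of $b$. We then show that positivity implies a uniform lower bound. Constants $C,C_1,C_2$ depend only on $d,M,\kappa,\nu$.

Take any $v$ as in the statement. After rescaling and adding an arbitrarily small constant, we may assume $r=k=1$, $z=(0,0)$ and $v>0$. The function $v/(1+v)$ is also a supersolution. Hence $w=\log(1+1/v)\ge0$ satisfies
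$$\partial_tw-\Delta w\le b\cdot\nabla w-|\nabla w|^2.\tag{5}$$
Note that $v\ge e^{-w}$, and that $w<1$ on $\{v\ge1\}$.

### Step 1. An integral bound

Let $\eta\in C_c^\infty(B_1)$ be radial and nonincreasing, with $\eta=1$ on $B_{3/4}$. Put
$$\bar w(t)=\frac{\int w\eta^2}{\int\eta^2},\qquad\mu(t)=|\{v(t)\ge1\}\cap B_{1/2}|.$$
Test (5) with $\eta^2$. Young's inequality, the bound $\int_{B_1}|b|^2\le C$, and the weighted Poincaré inequality $\int(w-\bar w)^2\eta^2\le C\int|\nabla w|^2\eta^2$ of [13] give
$$\bar w'\le C-C^{-1}\int|\nabla w|^2\eta^2\le C-C^{-1}\mu(t)(\bar w-1)_+^2.$$
Thus $y=\bar w-1-C(t+1)$ satisfies $y'\le-C^{-1}\mu y_+^2$. By assumption $\int_{-1}^{-1/2}\mu\ge\frac14|Q_1^-|$, so $y\le C$ on $[-\frac12,0]$. Therefore
$$\sup_{-1/2\le t\le0}\int_{B_{3/4}}w(t)\le C.$$

### Step 2. A potential bound

Put
$$V=|b|^21_{[-1,0]\times B_1},\qquad U(t)=\int_0^1g_\sigma*V(t-\sigma)\,d\sigma.$$
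Then $\sup_t\|V(t)\|_{L^{d/2,\infty}}\le C$. The right side of (5) is at most $|b|^2/4$, so $w-U$ is subcaloric in $Q_1$. The mean value inequality and Step 1 give
$$w\le C+U\qquad\text{on }[-\tfrac14,0]\times B_{1/2}.\tag{6}$$
In particular, $\delta_*\ge\exp(-C-\|b\|_\infty^2)>0$. Also, by (3),
$$\sup_{-1/4\le t\le0}\|w(t)\|_{L^p(B_{1/2})}\le C_p\qquad\text{for all }p<\infty.\tag{7}$$

### Step 3. Good times

We claim that
$$\int_{-1/8}^0\ \sup_{\bar B_{1/4}}w(t)\,dt\le C_1.\tag{8}$$
This is the only step that uses $\nu<\infty$ and the bound on $\kappa$.

For each $t$ and $j\in\mathbb Z$, put
$$E_j(t)=\{x\in B_1:2^j<|c(t,x)|\le2^{j+1}\},\qquad\theta_j(t)=2^j|E_j(t)|^{1/d}.$$
By (H2), $\sum_j\theta_j^\nu\le C$. Given $\varepsilon>0$, write $c1_{B_1}=c'+c''$, where $c''$ is the restriction of $c$ to the sets $E_j$ with $\theta_j>\varepsilon$. Then
$$\|c'(t)\|_{L^{d,\infty}}\le C\varepsilon,\qquad|c''|^2\le\sum_{\theta_j>\varepsilon}4^{j+1}1_{E_j},\qquad\sum_{\theta_j>\varepsilon}4^j|E_j|^{2/d}\le C\varepsilon^{2-\nu}.$$

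By (2), we can fix $\varepsilon$ so that $h=a+c'$ satisfies the hypothesis of Lemma 4 with some $\kappa'<4(1-2/d)$. That lemma then applies with some $p_0\in(1,d/2)$. So, for every Borel set $E$ and $s\in[-1,0]$,
$$\int_s^0\|S(t,s)1_E\|_\infty\,dt\le\int_0^\infty\min\{1,C|E|^{1/p_0}\sigma^{-d/(2p_0)}\}\,d\sigma\le C|E|^{2/d}.$$
By the layer-cake formula, every $F\ge0$ satisfies
$$\int_s^0\|S(t,s)F\|_\infty\,dt\le C\int_0^\infty|\{F>\lambda\}|^{2/d}\,d\lambda.\tag{9}$$

Now let $\zeta$ be a smooth cutoff with values in $[0,1]$, supported in $(-\frac14,0]\times B_{1/2}$ and equal to $1$ on $[-\frac18,0]\times\bar B_{1/4}$. Put $\mathcal L=\partial_t-\Delta-h\cdot\nabla$. By (5), $\mathcal Lw\le\frac12|c''|^2-\frac12|\nabla w|^2$. Hence
$$\mathcal L(\zeta^2w)=\zeta^2\mathcal Lw-4\zeta\nabla\zeta\cdot\nabla w+w\mathcal L(\zeta^2)\le|c''|^2+F,$$
where $F=C(1+w+w|h|)1_{B_{1/2}}$. Duhamel's formula gives
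$$(\zeta^2w)(t)\le\int_{-1/4}^tS(t,s)\big(|c''(s)|^2+F(s)\big)\,ds.$$

By (7), $F(s)$ is bounded in $L^{3d/4}(B_{1/2})$, uniformly in $s\in[-\frac14,0]$. Since $3d/4>d/2$, the right side of (9) is at most $C$ for $F(s)$. For $|c''(s)|^2$, apply (9) to each term $4^{j+1}1_{E_j}$ and sum. Taking suprema in $x$ and integrating in $t$ proves (8).

### Step 4. Good spheres

Let $N\ge1$ be an integer and let $\rho=1/(8N)$. Call $i\in\{1,\dots,N\}$ *good* if
$$\frac1{|B_{\rho/2}|}\int_{B_{\rho/2}(x)}w(t,y)\,dy\le C_2\qquad\text{whenever }-\rho\le t\le0\text{ and }|x|=i\rho.$$
We claim that, for a suitable $C_2$ **independent of $N$**, at least $N/2$ indices are good.

By (6), the average above is at most $C+C\,(g_{\rho^2}*U(t))(x)$. Let $\ell$ range over the numbers $2^j\rho\le4$ with $j\ge1$, and put
$$\phi_{\ell,i}(s)=\ell^2\sup_{|x|=i\rho}(g_{\ell^2}*V(s))(x),\qquad\Gamma_{\ell,i}=\Big(\ell^{-2}\int_{-\rho-\ell^2}^0\phi_{\ell,i}(s)^d\,ds\Big)^{1/d}.$$
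If $\sigma+\rho^2\in[\ell^2/4,\ell^2]$, then $g_{\sigma+\rho^2}\le2^dg_{\ell^2}$. So for $t\in[-\rho,0]$ and $|x|=i\rho$, Hölder's inequality gives
$$(g_{\rho^2}*U(t))(x)\le C\sum_\ell\ell^{-2}\int_{t-\ell^2}^t\phi_{\ell,i}(s)\,ds\le C\sum_\ell\Gamma_{\ell,i}.$$

For $|y-x|\le\ell$ we have $g_{\ell^2}(x-\cdot)\le Cg_{2\ell^2}(y-\cdot)$. Therefore
$$\phi_{\ell,i}(s)^d\le C\ell^d\int_{\{||y|-i\rho|\le\ell\}}(g_{2\ell^2}*V(s))^d\,dy.$$
Each $y$ lies in at most $3\ell/\rho=24N\ell$ of these shells. By (3), $\|g_{2\ell^2}*V(s)\|_d^d\le C\ell^{-d}$. Thus $\frac1N\sum_i\phi_{\ell,i}(s)^d\le C\ell$. By Jensen's inequality,
$$\frac1N\sum_{i=1}^N\sum_\ell\Gamma_{\ell,i}\le C\sum_\ell\Big(\frac{(\rho+\ell^2)\ell}{\ell^2}\Big)^{1/d}=C\sum_\ell\Big(\frac\rho\ell+\ell\Big)^{1/d}\le C.$$
The last sum is bounded by two geometric series, independently of $\rho$. The claim follows from Chebyshev's inequality.

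### Step 5. Self-improvement

Put $k_0=e^{-2C_2}$ and fix $N=\lceil8/k_0\rceil$. By (8), for $i=1,\dots,N+1$ we can choose
$$t_i\in[-(2i+1)\rho^2,-2i\rho^2]\quad\text{with}\quad v(t_i,\cdot)\ge e^{-C_1/\rho^2}\text{ on }\bar B_{1/4}.$$
Put $\mathcal C_i=[t_i,0]\times\bar B_{i\rho}$ and $v_i=\min_{\mathcal C_i}v$. These cylinders lie in $[-\rho,0]\times\bar B_{1/4}$. They satisfy $Q_\rho(z')\subset\mathcal C_{i+1}$ for every $z'\in\mathcal C_i$. In particular,
$$v(0,0)\ge v_1\ge\dots\ge v_{N+1}>0.$$

Let $k_1=\min\{k_0/2,\ e^{-C_1/\rho^2}\}$, and suppose that $v(0,0)<k_1$. By the minimum principle, $v_i$ is attained on the parabolic boundary of $\mathcal C_i$. It is not attained on the bottom, because $v_i<k_1$. So $v_i=v(z_i)$ for some $z_i\in[t_i,0]\times\partial B_{i\rho}$.

Let $i$ be good. Then $w\le2C_2$, and hence $v\ge k_0$, on at least half of $Q_\rho^-(z_i)$. The function $v-v_{i+1}$ is a nonnegative supersolution on $Q_\rho(z_i)$, and it is at least $k_0/2$ on that half. The definition of $\delta_*$ gives
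$$v_i-v_{i+1}\ge\delta_*k_0/2.$$
Summing over the good indices yields $v(0,0)\ge Nk_0\delta_*/4\ge2\delta_*$.

So in all cases $v(0,0)\ge\min\{k_1,2\delta_*\}$. Since the cylinder and $v$ were arbitrary,
$$\delta_*\ge\min\{k_1,2\delta_*\}.\tag{10}$$
As $\delta_*>0$, this forces $\delta_*\ge k_1$. The constant $k_1$ depends only on $d,M,\kappa,\nu$. ∎

## 4. Proof of Theorem 2(2)

Normalize so that $\|u\|_\infty+\|f\|_\infty\le1$.

**Hölder bound.** Fix $z_0=(t_0,x_0)$ and $r\le1$. Let $\omega$ be the oscillation of $u$ on $Q=Q_{2r}(z_0)$. The functions
$$u-\inf_Qu+(t-t_0+4r^2),\qquad\sup_Qu-u+(t-t_0+4r^2)$$
are nonnegative supersolutions on $Q$. One of them is at least $\omega/2$ on half of $Q_r^-(z_0)$. For a small $\theta=\theta(d)$, it is then at least $\omega/2$ on a quarter of $Q_r^-(z)$, for every $z\in Q_{\theta r}(z_0)$. Part 1 gives
$$\operatorname{osc}_{Q_{\theta r}(z_0)}u\le(1-\delta/2)\operatorname{osc}_{Q_{2r}(z_0)}u+4r^2.$$
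Iteration gives the Hölder bound, with some $\alpha\in(0,1)$.

**Gradient bound.** Define $p_*$ by $d/p_*=2-5\alpha/8$. Then
$$1<p_*\le\frac{r_*}2,\qquad\frac1{\ell_*}:=\frac1{p_*}-\frac1{r_*}>\frac1d.\tag{11}$$
Let $\Lambda=\sup_t\|\nabla u(t)\|_{\tilde L^{r_*}}$, which is finite by assumption. Since $\ell_*<d$, we have $\|b\cdot\nabla u(t)\|_{\tilde L^{p_*}}\le C\Lambda$. Put
$$\Psi(t)=\int_0^1\sigma^{(\alpha-1)/2}\,|\nabla g_\sigma|*|b\cdot\nabla u|(t-\sigma)\,d\sigma.$$
We have $d/p_*-2d/r_*=7\alpha/8$, so (4) gives
$$\|\Psi(t)\|_{\tilde L^{r_*/2}}\le C\Lambda\int_0^1\sigma^{-1+\alpha/16}\,d\sigma\le C\Lambda.$$

Apply Duhamel's formula on $[t-\tau,t]$, and use the Hölder bound for the initial term. For every $\tau\in(0,1]$ this gives
$$|\nabla u(t,x)|\le C\tau^{(\alpha-1)/2}+\tau^{(1-\alpha)/2}\Psi(t,x).$$
Choose $\tau^{1-\alpha}=(1+\Psi(t,x))^{-1}$. Then $|\nabla u|^2\le C(1+\Psi)$. Thus $\Lambda^2\le C(1+\Lambda)$, and $\Lambda\le C$. ∎

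## 5. Proof of Theorem 1

### 5.1 Two lemmas on Itô processes

**Lemma 5.** *Let $1\le\mu\le2$. Let $X_t=x+\int_0^t\beta_s\,ds+\sqrt2W_t$, where $\beta$ is progressively measurable and $K=\mathbb E\int_0^T|\beta_s|^\mu ds<\infty$. Then $X_t$ has a density $\pi_t$ for a.e. $t$, and*
$$\int_0^T\|\pi_t\|_{p'}\,dt\le C(1+K)\qquad(d/\mu<p<\infty).\tag{12}$$
*Moreover, if $p\le\infty$, $q<\infty$ and $d/p+\mu/q<\mu$, then*
$$\mathbb E\int_0^T|f(t,X_t)|\,dt\le C(1+K)^{1-1/q}\|f\|_{L^q_tL^p_x}.\tag{13}$$
*The constants depend only on $d$, $T$ and the exponents.*

*Proof.* First add to $X$ an independent centred Gaussian vector with covariance $2\varepsilon I$. The densities $\pi_t$ are then uniformly bounded, so $Y=\int_0^T\|\pi_t\|_{p'}dt$ is finite. For $\phi\in C_c^\infty$, Itô's formula gives
$$\mathbb E\phi(X_t)=(g_{t+\varepsilon}*\phi)(x)+\int_0^t\mathbb E\big[\beta_s\cdot(\nabla g_{t-s}*\phi)(X_s)\big]ds.$$
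Put $k(s)=\mathbb E|\beta_s|^\mu$. By Hölder's inequality, the integrand is at most $k(s)^{1/\mu}\|\pi_s\|_{p'}^{1/\mu'}\|\nabla g_{t-s}*\phi\|_{p\mu'}$ in absolute value. Hence
$$\|\pi_t\|_{p'}\le Ct^{-\frac d{2p}}+C\int_0^t(t-s)^{-\frac12-\frac d{2p\mu}}k(s)^{1/\mu}\|\pi_s\|_{p'}^{1/\mu'}ds.$$
Both time singularities are integrable, because $p>d/\mu\ge d/2$. Integrating in $t$ gives $Y\le C+CK^{1/\mu}Y^{1-1/\mu}$, so $Y\le C(1+K)$. Let $\varepsilon\to0$. Lower semicontinuity of the norm and Fatou's lemma give (12).

Inequality (13) is trivial for $p=\infty$. For $p<\infty$, put $\vartheta=1-1/q$, so that $\vartheta p>d/\mu$. Since $\|\pi_t\|_1=1$, interpolation gives $\|\pi_t\|_{p'}\le\|\pi_t\|_{(\vartheta p)'}^\vartheta$. Now use Hölder's inequality and (12). ∎

Lemma 5 with $\mu=1$ and a stopping argument show that a weak solution spends no time in a Lebesgue-null subset of $[0,T]\times\mathbb R^d$. So we may modify $b$ on null sets.

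**Lemma 6.** *Let $b_n$ be bounded Borel fields converging to $b$ locally in measure. Let $X^n$ solve (1) with drift $b_n$. Suppose that $\sup_n\mathbb E\int_0^T|b_n(t,X_t^n)|^\mu dt<\infty$ for some $\mu\in(1,2]$. Then a subsequence converges in law to a weak solution with drift $b$.*

*Proof.* By Hölder's inequality the pairs $(X^n,W^n)$ are tight. By Skorokhod's theorem, we may assume that a subsequence converges uniformly a.s. to $(X,W)$. The limit $W$ is a Brownian motion in the filtration of $(X,W)$.

By (13), for a large finite $P$ we have $\mathbb E\int|f(t,X_t^n)|dt\le C\|f\|_{L^P_{t,x}}$ uniformly in $n$. The process $X$ inherits this bound. Let $[\,\cdot\,]_k$ be the projection of $\mathbb R^d$ onto $\bar B_k$. Approximating $[b]_k$ in $L^P_{\rm loc}$ by bounded continuous fields shows that, for each $k$,
$$[b_n]_k(t,X^n_t)\to[b]_k(t,X_t)\quad\text{in }L^1(dt\,d\mathbb P).$$
The uniform $\mu$-th moment bound lets us remove the truncation. We can then pass to the limit in (1). ∎

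### 5.2 Part 1

Take $\alpha$ from Theorem 2 and put
$$m=2-\alpha/2.$$
If $X$ satisfies (Kr), apply that estimate to $|a+c|^m$ with $d/2<p<d/m$ and $q$ large. Since $e\in L^2_tL^\infty_x$, it follows that $X\in\mathcal S_m$.

**Reduction to $e=0$.** Let $X\in\mathcal S_m$. Novikov's condition holds for $e(t,X_t)$. So there is an equivalent measure $\mathbb Q$ under which $W'=W+2^{-1/2}\int_0^\cdot e(t,X_t)dt$ is a Brownian motion. Under $\mathbb Q$, the process $X$ is an $\mathcal S_m$ solution with drift $a+c$. Moreover, $W'$ is a functional of $X$, and
$$\frac{d\mathbb P}{d\mathbb Q}=\exp\Big(2^{-1/2}\int_0^Te(t,X_t)\cdot dW'_t-\frac14\int_0^T|e(t,X_t)|^2dt\Big).\tag{14}$$
Thus the $\mathbb Q$-law of $X$ determines its $\mathbb P$-law. We may therefore assume $b=a+c$.

**The backward equation.** Extend $b$ by zero in time, and let $b_n$ be its space-time mollifications. Fix $f\in C_c^\infty((0,T)\times\mathbb R^d)$. Let $u_n$ be the bounded smooth solution of
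$$\partial_tu_n+\Delta u_n+b_n\cdot\nabla u_n+f=0,\qquad u_n=0\text{ for }t\ge T.$$
Then $|u_n|\le T\|f\|_\infty$, and each $\nabla u_n$ is bounded. Theorem 2 applies after time reversal. It gives $\sup_{n,t}\|\nabla u_n(t)\|_{\tilde L^{r_*}}<\infty$, and it gives a subsequence converging locally uniformly to a bounded continuous function $u^f$. This subsequence is chosen without reference to any solution of (1).

**Identification of the law.** Let $X\in\mathcal S_m$. For $R>|x|$ put
$$\tau=T\wedge\inf\Big\{t:|X_t|\ge R\ \text{ or }\int_0^t|b(s,X_s)|^mds\ge R\Big\}.$$
By Itô's formula,
$$u_n(t\wedge\tau,X_{t\wedge\tau})+\int_0^{t\wedge\tau}f(s,X_s)\,ds-\int_0^{t\wedge\tau}\big((b-b_n)\cdot\nabla u_n\big)(s,X_s)\,ds$$
is a martingale.

Apply Lemma 5 with $\beta_t=b(t,X_t)1_{\{t<\tau\}}$ and $\mu=m$. The resulting process agrees with $X$ up to $\tau$. Since $d/p_*<m$, its densities satisfy $\int_0^T\|\pi_t\|_{p_*'}dt<\infty$. By (11),
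$$\mathbb E\int_0^\tau\big(|b-b_n||\nabla u_n|\big)(t,X_t)\,dt\le C_R\int_0^T\|\pi_t\|_{p_*'}\,\|(b-b_n)(t)\|_{L^{\ell_*}(B_R)}\,dt.$$
Since $\ell_*<d$, the last factor is uniformly bounded and tends to $0$ in measure on $[0,T]$. So the right side tends to $0$.

Let $n\to\infty$ and then $R\to\infty$. Almost surely $\tau=T$ for large $R$, because $X\in\mathcal S_m$. Bounded convergence gives
$$\mathbb E\Big[\int_s^Tf(t,X_t)\,dt\ \Big|\ \mathcal F_s\Big]=u^f(s,X_s).\tag{15}$$

Suppose that two $\mathcal S_m$ solutions give the same law to $(X_{t_0},\dots,X_{t_k})$, where $0=t_0<\dots<t_k<T$. This is true for $k=0$. By (15), they give the same value to
$$\mathbb E\Big[G(X_{t_0},\dots,X_{t_k})\int_{t_k}^Tf(t,X_t)\,dt\Big]$$
for all bounded Borel $G$ and all $f$. Let $f$ concentrate in time at $t_{k+1}\in(t_k,T)$. By path continuity, the laws of $(X_{t_0},\dots,X_{t_{k+1}})$ agree. By induction, the two solutions have the same law. ∎

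### 5.3 Part 2

First let $b=a$. Let $X^n$ solve (1) with the mollified drift $a_n$. Lemma 4 applies for every $p>d/2$. So, from any initial point $(s,y)$,
$$\mathbb E_{s,y}\int_s^T|f(t,X_t^n)|\,dt\le C\|f\|_{L^q_tL^p_x}\qquad(d/p+2/q<2).\tag{16}$$

Let $\tau_0=0$, and let $\tau_{j+1}$ be the first exit time from $B_1(X^n_{\tau_j})$ after $\tau_j$. Here we continue the process with zero drift after $T$. Use the strong Markov property, and apply (16) to the restriction of $|a_n|$ to $[\tau_j,\tau_j+h]\times B_1(X^n_{\tau_j})$, with $p=3d/4$ and $q=4$. This gives
$$\mathbb P(\tau_{j+1}\le\tau_j+h\mid\mathcal F_{\tau_j})\le C(h^{1/4}+h^{1/2})\le\tfrac12$$
for a small $h$ independent of $n$ and $j$. Hence $\mathbb Ee^{-\tau_j}$ decays geometrically, and $\sum_j\mathbb P(\tau_j<T)\le C$.

Applying (16) on each interval $[\tau_j,\tau_{j+1}]$ and summing proves (Kr) for $X^n$. The constant depends only on $d,M,\kappa,T,p,q$. Taking $f=|a_n|^{3/2}$ verifies the hypothesis of Lemma 6. The limiting solution inherits (Kr) with the same constant.

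To add $e$, change the measure by the density (14), which has finite moments of all orders. Then (Kr) follows from Hölder's inequality and from (Kr) for $|f|^{1+\varepsilon}$, with $\varepsilon>0$ small. ∎

### 5.4 Part 3

We may assume $q<\infty$. Put $b_n=b1_{\{|b|\le n\}}$, let $X^n$ be the corresponding solutions, and let $K_n=\mathbb E\int_0^T|b_n(t,X^n_t)|^mdt$. Inequality (13), with $\mu=m$ and $f=|b_n|^m$, gives
$$K_n\le C(1+K_n)^{1-m/q}\|b\|^m_{L^q_tL^p_x}.$$
So $K_n$ is bounded, and Lemma 6 gives a weak solution.

Choose $\theta>1$ with $\theta(d/p+m/q)<1$. Suppose $X\in\mathcal S_\mu$ with $1\le\mu\le m$. Stop the drift when $\int_0^t|b(s,X_s)|^\mu ds$ reaches $R$. Apply (13) to $f=|b|^{\theta\mu}$, with exponents $p/(\theta\mu)$ and $q/(\theta\mu)$. Letting $R\to\infty$ shows that $X\in\mathcal S_{\theta\mu}$.

Starting from $\mu=1$, finitely many such steps show that every weak solution lies in $\mathcal S_m$. Part 1 now applies. ∎

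## 6. Proof of Theorem 3

### 6.1 Non-existence

Starting from $[0,1)$, cut each interval $I$ into 256 equal half-open pieces. Call the odd-numbered pieces the *gaps* of $I$ and the even-numbered pieces its *children*. Repeat the construction in every child. For $t$ in a gap of $I$, put
$$b(t,x)=-\frac{A}{|I|}\,x\,1_{\{|x|^2\le A|I|\}},$$
where $A=A(d)$ is large. Put $b=0$ at all remaining times. Then $\|b(t)\|_d\le C_dA^2$ and $x\cdot b\le0$.

Suppose $X$ is a weak solution. For an interval $I$ of the construction with left endpoint $s$, put
$$G_I=\{|X_s|^2\le|I|\},\qquad\mathbb P_I=\mathbb P(\,\cdot\mid\mathcal F_s),\qquad L_I=\int_I|b(t,X_t)|\,dt.$$

**Claim 1.** *On $G_I$, we have $\mathbb P_I(G_J\text{ holds for all children }J\text{ of }I)\ge3/4$.*

Since $x\cdot b\le0$, Itô's formula and optional stopping give, on $G_I$,
$$\mathbb P_I\Big(\sup_I|X|^2\ge A|I|\Big)\le\frac{1+2d}A.$$
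Outside this event the drift is linear along the path on each gap $[t',t'')$ of $I$. So
$$X_{t''}=e^{-A/256}X_{t'}+\xi,\qquad\xi=\sqrt2\int_{t'}^{t''}e^{-A(t''-t)/|I|}dW_t.$$
Here $\xi$ is independent of $\mathcal F_s$, and $\mathbb E|\xi|^2\le d|I|/A$. Choose $A$ so that
$$e^{-A/256}\sqrt A\le\frac1{32},\qquad\frac{1+2d+128\cdot32^2d}A\le\frac14.$$
Then, with $\mathbb P_I$-probability at least $3/4$, we have $|X_{t''}|\le\sqrt{|I|}/16$ for all 128 gaps. This proves Claim 1.

**Claim 2.** *For all $k\ge0$ and all $I$, we have $\mathbb P_I(L_I\ge2^k\sqrt{|I|}/8)\ge1/2$ on $G_I$.*

Let $k=0$. The left endpoints of the first and last children of $I$ are at least $|I|/2$ apart. The increment of $\sqrt2W$ between them has length at least $\sqrt{|I|}/4$ with probability at least $3/4$. If the event of Claim 1 also occurs, the increment of $X$ has length at most $\sqrt{|I|}/8$. Then $L_I\ge\sqrt{|I|}/8$.

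Assume the claim for $k$. Say that a child $J$ *fails* if $G_J$ holds and $L_J<2^k\sqrt{|J|}/8$. Given the past at its left endpoint, each child fails with probability at most $1/2$. By Chebyshev's inequality for martingale differences, the $\mathbb P_I$-probability of at least 96 failures is at most $(128/4)/32^2=1/32$. Combine this with Claim 1. With $\mathbb P_I$-probability at least $1/2$,
$$L_I\ge32\cdot\frac{2^k}8\cdot\frac{\sqrt{|I|}}{16}=\frac{2^{k+1}}8\sqrt{|I|}.$$
This proves Claim 2.

Hence $\mathbb P(L_I=\infty)\ge\frac12\mathbb P(G_I)$. Take $I$ to be the first child of $[0,1)$. The drift is bounded before $I$, so $\mathbb P(G_I)>0$ by Girsanov's theorem, whatever the starting point. This contradicts the definition of a weak solution. ∎

### 6.2 Non-uniqueness for a divergence-free drift

Fix a Brownian motion $W$ with its completed natural filtration. For a progressively measurable $\beta$, write
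$$\|\beta\|=\mathbb E\int_0^1|\beta_t|\,dt,\qquad X^\beta_t=\int_0^t\beta_s\,ds+\sqrt2W_t.$$

Fix a divergence-free $\Phi\in C_c^\infty(B_1;\mathbb R^d)$ with $\Phi(0)=e_1$. Let $C_0$ be its Lipschitz constant. For a unit vector $\omega$, let $\Phi_\omega$ be a rotated copy with $\Phi_\omega(0)=\omega$. Fix $A$ with $(1+C_0)\sqrt{d/A}\le1/4$, and put $M_0=A\|\Phi\|_d$.

Call a pair $(b,\beta)$ *admissible* if $\|\beta\|<\infty$ and $b$ is a bounded Borel field, uniformly Lipschitz in $x$, with $\operatorname{div}b=0$ and $\sup_t\|b(t)\|_d\le M_0$. Its *defect* is
$$D(b,\beta)=\|\beta-b(\cdot,X^\beta)\|.$$

**Lemma 7.** *Let $(b,\beta)$ be admissible with defect $D$, and let $\varepsilon>0$. There is an admissible pair $(b',\beta')$ such that*
$$D(b',\beta')\le\tfrac14D+\varepsilon,\qquad\|\beta'-\beta\|\le3D+\varepsilon,$$
$$\mathbb E|X_1^{\beta'}-X_1^\beta|\le\varepsilon,\qquad|\{t:b'(t,\cdot)\ne b(t,\cdot)\}|\le\varepsilon.$$

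*Proof.* We let the defect accumulate over short intervals. A small fast bump then carries the particle through the accumulated displacement.

*Construction.* Write $X=X^\beta$ and $r_t=\beta_t-b(t,X_t)$. Put $t_i=i/n$ and $\Delta_i=\int_{t_{i-1}}^{t_i}r_t\,dt$. Fix $n$ so large that
$$\varpi:=\mathbb E\max_i\int_{t_{i-1}}^{t_i}|r_t|\,dt\quad\text{satisfies}\quad(1+\operatorname{Lip}b)\,\varpi\le\varepsilon/2.$$

Let $0<h<1/n$. For $1\le i<n$, choose $\mathcal F_{t_i}$-measurable random vectors $Y_i$ and $Z_i\ne0$, taking finitely many values, such that
$$\mathbb E|Y_i-(X_{t_i}-\Delta_i)|+\mathbb E|Z_i-\Delta_i|\le h.$$
List the values of $(Y_i,Z_i)$ as $(y_{ij},z_{ij})$, attained on events $\Omega_{ij}$. Choose distinct times $s_{ij}\in(t_i,t_i+h)$. For small $\lambda>0$, the *slots*
$$J_{ij}=[s_{ij},\,s_{ij}+\lambda|z_{ij}|/A]$$
are disjoint and lie in $(t_i,t_i+h)$. For $t\in J_{ij}$, with $\omega=z_{ij}/|z_{ij}|$, put
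$$\gamma(t)=y_{ij}+\frac A\lambda(t-s_{ij})\,\omega,\qquad b'(t,x)=\frac A\lambda\Phi_\omega\Big(\frac{x-\gamma(t)}\lambda\Big).$$
Outside the slots put $b'=b$. On the slots, $\|b'(t)\|_d=M_0$. Their total length tends to $0$ with $\lambda$.

The $i$-th *ride* is the random interval $[\sigma_i,\sigma_i']$ that equals $J_{ij}$ on $\Omega_{ij}$. Put $\theta=A/\lambda^2$. Define $X'=X^{\beta'}$ by the linear equation
$$\beta_t'=\begin{cases}\dot\gamma(t)-\theta(X'_t-\gamma(t))&\text{during rides},\\ b(t,X_t)&\text{otherwise}.\end{cases}$$
The pair $(b',\beta')$ is admissible.

Below, $o(1)$ refers to letting first $\lambda\to0$ and then $h\to0$. We write $\xi\approx\xi'$ if $\mathbb E|\xi-\xi'|=o(1)$.

*Tracking.* During a ride, $X'-\gamma$ is an Ornstein–Uhlenbeck process. So on $\Omega_{ij}$, for $t\in J_{ij}$,
$$\mathbb E\big[|X'_t-\gamma(t)|\,\big|\,\mathcal F_{s_{ij}}\big]\le e^{-\theta(t-s_{ij})}|X'_{s_{ij}}-y_{ij}|+\sqrt{d/\theta}.\tag{17}$$
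Between rides, $d(X'-X)=-r\,dt$. Put $\sigma_0'=0$. Induction on $i$, using (17), gives
$$X'_{\sigma_i}\approx X_{t_i}-\Delta_i\approx Y_i,\qquad X'_{\sigma_i'}\approx Y_i+Z_i\approx X_{\sigma_i'}.$$
Hence the expected supremum of $|X'-X|$ outside rides is at most $\varpi+o(1)$. In particular, $\mathbb E|X_1'-X_1|\le\varpi+o(1)$.

Integrating (17) also gives
$$\mathbb E\int_{\rm rides}\theta|X'-\gamma|\,dt\le\sqrt{d/A}\sum_i\mathbb E|Z_i|+o(1)\le\sqrt{d/A}\,D+o(1).\tag{18}$$
Since $\mathbb E\int_{\rm rides}|\dot\gamma|\,dt=\sum_i\mathbb E|Z_i|\le D+o(1)$, we obtain
$$\|\beta'-\beta\|\le D+\|\beta'-b(\cdot,X)\|\le3D+o(1).$$

*The new defect.* There are three contributions.

* Outside all slots, $|\beta'-b'(t,X')|\le(\operatorname{Lip}b)|X-X'|$. This contributes at most $\varepsilon/2+o(1)$.
* During rides, $b'(t,\gamma)=\dot\gamma$, so $|\beta'-b'(t,X')|\le(1+C_0)\theta|X'-\gamma|$. By (18), this contributes at most $D/4+o(1)$.
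* On $J_{ij}\times\Omega_{ij}^c$, the term $|\beta'|$ contributes $O(\lambda)$. The term $|b'(t,X')|$ contributes at most
$$\|\Phi\|_\infty|z_{ij}|\sup_{t\in J_{ij}}\mathbb P\big(\Omega_{ij}^c\cap\{|X'_t-\gamma(t)|\le\lambda\}\big).$$

To bound the last probability, choose $\ell>0$, independent of small $\lambda$, such that $[t-\ell,t]$ lies after $t_i$ and meets no other slot. On $\Omega_{ij}^c$, the drift of $X'$ on this interval is bounded by $\|b\|_\infty$. Girsanov's theorem and the Cauchy–Schwarz inequality bound the probability by $O(\lambda^{d/2})$.

There are finitely many slots, so the third contribution vanishes as $\lambda\to0$. Choosing $h$ and then $\lambda$ small proves the lemma. ∎

Start from $b_0=0$ and $\beta_0=Le_1$, where $L>0$. Apply Lemma 7 with $\varepsilon=2^{-k}$ at step $k\ge1$. The defects satisfy $D_k\le D_{k-1}/4+2^{-k}$, so they are summable. The norms $\|\beta_k-\beta_{k-1}\|$ are therefore summable too. Consequently:

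* $\beta_k\to\beta$ in norm and $dt\,d\mathbb P$-a.e.;
* $X^{\beta_k}\to X:=X^\beta$ uniformly, almost surely;
* $\beta_k-b_k(\cdot,X^{\beta_k})\to0$ a.e.

By the Borel–Cantelli lemma, for a.e. $t$ the sequence $b_k(t,\cdot)$ is eventually constant. Call its final value $b(t,\cdot)$, and put $b=0$ at the exceptional times. Each $b(t,\cdot)$ is continuous and divergence-free, with $\|b(t)\|_d\le M_0$. It follows that $\beta_t=b(t,X_t)$ a.e. So $X$ is a strong solution of (1) from $0$, and
$$\mathbb E|X_1-Le_1-\sqrt2W_1|\le1.$$

By Section 5.3, there is also a solution $\tilde X$ satisfying (Kr), with constants depending only on $d$, $M_0$ and the exponents. Apply (Kr) to $|b|$ with $(p,q)=(d,4)$. This gives $\mathbb E|\tilde X_1|\le C$, independently of $L$. For large $L$, the laws of $X$ and $\tilde X$ differ. ∎

### 6.3 Failure in weak $L^d$

Put $\gamma(t)=2\sqrt t\,e_1$ and $\varepsilon(t)=\varepsilon_0/(1-\log t)$, where $4(d+2)\varepsilon_0^2=1/4$. For $|y|\le\sqrt t$ define
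$$b(t,\pm\gamma(t)+y)=\pm\dot\gamma(t)-\frac{(d+2)\,y}{|y|^2+t\varepsilon(t)^2}.$$
Put $b=0$ outside these two disjoint balls.

The field $b$ is odd in $x$. On each ball $|b|\le(d+3)/|y|$, so $b\in L^\infty_tL^{d,\infty}_x$. Also $\|b(t)\|_\infty\le Ct^{-1/2}(1-\log t)$, which lies in $L^q(0,1)$ for every $q<2$. Hence every weak solution belongs to $\mathcal S_m$ for all $m<2$.

Let $X^n=\gamma$ on $[0,1/n]$, and let $X^n$ solve the equation afterwards. Put $Y=X^n-\gamma$. For $t\ge1/n$, until $|Y_t|$ reaches $\sqrt t$, the Itô drift of $|Y_t|^4/t^2$ is at most
$$\frac{4(d+2)}{t^2}\Big(|Y|^2-\frac{|Y|^4}{|Y|^2+t\varepsilon(t)^2}\Big)\le\frac{4(d+2)\varepsilon(t)^2}t.$$
The right side has integral $1/4$ over $(0,1)$. Optional stopping gives $\mathbb P(|X^n_1-2e_1|\le1)\ge3/4$.

The laws of $X^n$ are tight, because $\int_0^1\|b(t)\|_\infty dt<\infty$. The drift is bounded on each interval $[\tau,1]$ with $\tau>0$. So the argument of Lemma 6 shows that a limit point $X$ solves the equation on each such interval. Letting $\tau\to0$, it solves (1) on $[0,1]$ with $X_0=0$.

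By the portmanteau theorem, $\mathbb P(|X_1-2e_1|\le1)\ge3/4$. Since $b$ is odd, $-X$ is also a weak solution, and it has a different law. ∎
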